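\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introtheorem}{Theorem}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rint}{\mathcal{O}_F}
\newcommand{\fr}{F_{\mathbb R}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Tred}{\mathbb T_{\mathrm{red}}}
\newcommand{\M}{\mathcal M}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sym}{\operatorname{Sym}}
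\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Sturm Bounds for the Cohomology of $\mathrm{GL}_n$]{Sturm Bounds for the Cohomology of $\mathrm{GL}_n$ over Totally Real and CM Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33, 11F75, 11F80, 11F66, 11H55}
\keywords{Sturm bound, Hecke algebras, Bianchi modular forms, torsion in cohomology, well-rounded lattices, multiplicity one}

\begin{document}

\begin{abstract}
We prove an effective analogue of Sturm's theorem for the integral cohomology of congruence subgroups of $\GL_n$ over a totally real or CM field, and in particular for Bianchi modular forms. The reduced Hecke algebra is generated over $\Z$ by the operators at the primes up to a bound that depends only on $n$, the level, the weight, and the degree and discriminant of the field. Hence one finite test decides every congruence between eigenclasses, whatever the prime and whether or not the classes lift to characteristic zero. The bound is doubly exponential, and singly exponential under GRH. Over an arbitrary number field we obtain a polynomial bound, valid away from polynomially many primes.
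\end{abstract}
\maketitle

\section*{Introduction}

A congruence between two modular forms is a statement about infinitely many Hecke eigenvalues. Sturm \cite{sturm} showed that finitely many of them suffice. For forms of weight $k$ on a congruence subgroup $\Gamma\subseteq\operatorname{SL}_2(\Z)$, it is enough to compare the Fourier coefficients of index at most
$$
\frac{k}{12}\,[\operatorname{SL}_2(\Z):\Gamma].
$$
The bound does not depend on the modulus of the congruence. For this reason it also provides generators of the integral Hecke algebra \cite{agashe_stein}. Analogues are known for Hilbert modular forms over real quadratic fields \cite{burgos_pacetti} and for the Fourier coefficients of Siegel modular forms \cite{richter_raum}.

These results concern sections of line bundles on algebraic varieties. The locally symmetric spaces of $\GL_n$ over a number field $F$ are not Hermitian when $n\geq3$, or when $n=2$ and $F$ has a complex place. The first example is that of Bianchi modular forms, where $n=2$ and $F$ is imaginary quadratic. Here the integral structure comes from singular cohomology, and no $q$-expansion principle is available. Moreover, the cohomology can have a large torsion subgroup, supported at very large primes \cite{sengun,bergeron_venkatesh}. Its eigenclasses need not lift to characteristic zero. Computations with such classes, as in \cite{agm}, compare eigenvalues at the first few primes, and one would like to know how many primes are enough.

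Two kinds of partial answers are known. In characteristic zero, Moreno \cite{moreno} and Brumley \cite{brumley} made the strong multiplicity one theorem effective. Their results detect the equality of two cuspidal representations, but not congruences. On the other hand, once a prime $p$ and a coefficient field have been fixed, two Galois representations can be compared at finitely many places by the method of Faltings and Serre \cite{faltings,achter}. This has been carried out for individual Bianchi forms \cite{dgp}. The resulting test depends on $p$ and on the coefficient field. To our knowledge, no bound valid for all $p$ was available, even for Bianchi forms of weight two.

In this paper we give such a bound. Let $F$ have degree $d$ and discriminant $D_F$, and fix integers $n\geq2$, $N\geq3$ and $k\geq0$. Let $H$ be the integral cohomology of $\GL_n$ over $F$ of principal level $N$, in all degrees, with polynomial coefficients of degree at most $k$. Let $\TT\subseteq\operatorname{End}(H)$ be the ring generated by the Hecke operators $T_{v,i}$, for $v\nmid N$ and $1\leq i\leq n$. Let $\Tred$ be its quotient by the nilradical. Every system of Hecke eigenvalues, in characteristic zero or in characteristic $p$, is a character of $\Tred$. We write $\TT(B)\subseteq\Tred$ for the subring generated by the $T_{v,i}$ with $v$ of norm at most $B$, and we put
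$$
Q=(k+1)\,N\,|D_F|.
$$
Our main results, Theorems~\ref{finite_index} and~\ref{generation}, can be stated together as follows.

\begin{introtheorem}
There is an effectively computable constant $C=C(n,d)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every number field $F$, the ring $\TT(Q^C)$ has finite index $\Delta$ in $\Tred$, and $\log\Delta\leq Q^C$.
\item If $F$ is totally real or CM, then $\TT(B)=\Tred$ for $B=\exp(\exp(Q^C))$. Under the Generalized Riemann Hypothesis one can take $B=\exp(Q^C)$.
\end{enumerate}
\end{introtheorem}

By (ii), two eigenclasses whose eigenvalues are congruent up to $B$ are congruent at every $v\nmid N$. This holds modulo any prime for torsion classes, and modulo any ideal for classes in characteristic zero (Theorem~\ref{sturm_all}). By (i), the polynomial bound $Q^C$ already suffices when the modulus is prime to $\Delta$ (Theorem~\ref{sturm_generic}). Part (ii) uses the Galois representations of Scholze \cite{scholze}. Unless $F$ is CM and contains an imaginary quadratic field, the construction given there relies on Arthur's endoscopic classification.

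The proof has three steps. First we bound the rank of $H$ and the order of its torsion subgroup. We follow Soul\'e's use of reduction theory and of Gabber's lemma \cite{soule_vandiver,soule_integers}, and we normalize well-rounded lattices by the method of de la Torre Dur\'an \cite{delatorre}. Next we show that any two systems of eigenvalues in characteristic zero, cuspidal or not, differ at a prime of polynomial norm. This step adapts Brumley's Rankin--Selberg argument. A comparison of volumes then gives (i), since the discriminant of an order is a nonzero integer. Only the primes dividing $\Delta$ remain, and we now have bounds for these primes and for the coefficient fields that occur. At each of them we apply Faltings's argument to all the Galois representations of level $N$ at once.

The table below places these bounds among the earlier ones.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
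\hline
Setting & Reference & What is detected & Bound\\
\hline
$n=2$, $F=\Q$ & \cite{sturm} & All congruences & Linear in the index\\
Any $n$, fixed $F$ & \cite{brumley} & Equality of cusp forms & Polynomial\\
Any $n$, any $F$ & Theorem~\ref{sturm_generic} & Congruences prime to $\Delta$ & $Q^C$\\
Totally real or CM & Theorem~\ref{sturm_all} & All congruences & $\exp(\exp(Q^C))$\\
\quad under GRH & Theorem~\ref{sturm_all} & All congruences & $\exp(Q^C)$\\
\hline
\end{tabular}
\caption{Bounds for comparing Hecke eigenvalues on $\GL_n$.}
\end{table}

Our result falls short of the classical theorem in two respects. The bound in (ii) is far too large for practical use. Also, it concerns eigenclasses, and says nothing about the nilradical of $\TT$. We therefore leave open the following stronger form of the problem.

\begin{question}
Is the full Hecke algebra $\TT$ generated by the $T_{v,i}$ with $v$ of norm at most $Q^{C}$, for some $C=C(n,d)$?
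\end{question}

\section{Preliminaries}

Throughout, implied constants are effectively computable and depend only on $n$ and $d$. Since $Q\geq3$, constant factors can be absorbed in $Q^{O(1)}$. We write $D=|D_F|$, and $q_v$ for the norm of a prime $v$ of $F$.

\subsection{Hermitian Lattices and Hecke Operators}
Let $\rint$ be the ring of integers of $F$ and let $\fr=F\otimes_\Q\R$. For $x\in\fr^n$, we let $|x|$ be the maximum of $|e(x_i)|$ over the coordinates $x_i$ and the embeddings $e\colon F\to\CC$. Thus $|x|\geq1$ for every nonzero $x\in\rint^n$.

By a \emph{lattice} we mean a projective $\rint$-module $L$ of rank $n$. A \emph{form} on $L$ is a function $h=\sum_{w}h_w$ on $L\otimes_\Z\R=\bigoplus_{w\mid\infty}L\otimes_{\rint}F_w$, where each $h_w$ is a positive-definite quadratic or Hermitian form. Let $X$ be the space of isomorphism classes of triples $(L,\eta,h)$, where $\eta$ is a basis of $L/NL$ over $\rint/N\rint$ and $h$ is a form up to positive scalars. In adelic terms,
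$$
X=\GL_n(F)\backslash\bigl(\GL_n(\fr)/\R_{>0}K_\infty\times\GL_n(\mathbb A_F^{f})/K(N)\bigr),
$$
where $K_\infty$ is a maximal compact subgroup and $K(N)$ is the principal congruence subgroup of level $N$. As $N\geq3$, the groups $\operatorname{Aut}(L,\eta)$ are torsion-free and $X$ is a manifold.

Let $\M$ be the local system on $X$ with fibre
$$
\M_L=\bigoplus_{j=0}^k\Sym^j_\Z(L^{\oplus n}),
$$
and put $H=H^*(X,\M)$. The rank of $\M$ is at most $(k+1)^{n^2d}$. By Cauchy's formula, $\M\otimes\CC$ contains the local system attached to each irreducible polynomial representation of $\prod_e\GL_n(\CC)$ of degree at most $k$. Every algebraic weight is therefore covered, up to a twist by a power of the norm of the determinant.

\begin{definition}
Let $v\nmid N$ and $1\leq i\leq n$. The \emph{Hecke operator} $T_{v,i}$ is given by the correspondence that sums over the sublattices $L'\subseteq L$ with $L/L'\cong(\rint/v)^i$. These carry the induced basis modulo $N$ and the induced form, and the coefficients are transported by the natural maps $\M_{L'}\to\M_L$. The operators $T_{v,i}$ generate a commutative subring $\TT$ of $\operatorname{End}(H)$. The rings $\Tred$ and $\TT(B)$ are defined as in the introduction.
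\end{definition}

\begin{remark}
Let $K(N)\subseteq K\subseteq\GL_n(\widehat{\mathcal O}_F)$. By the Hochschild--Serre spectral sequence, a polynomial in the $T_{v,i}$ that is nilpotent on $H$ is nilpotent on each orbifold cohomology group of level $K$. Our results thus apply to all these levels, for instance to $\Gamma_0(\mathfrak n)$ and $\Gamma_1(\mathfrak n)$ with $\mathfrak n\mid N$.
\end{remark}

\subsection{The Reduced Hecke Algebra}
The group $H$ is finitely generated, so $\TT$ is finite over $\Z$.

\begin{lemma}\label{structure}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item For an algebraically closed field $\kappa$, the systems of eigenvalues of the $T_{v,i}$ on $H^*(X,\M\otimes\kappa)$ are exactly the homomorphisms $\Tred\to\kappa$.
\item We have $\Tred=\TT_0\times\TT_f$, where $\TT_0$ is an order in a product of number fields and $\TT_f$ is a product of finite fields. Moreover,
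$$\operatorname{rank}\TT_0\leq\operatorname{rank}H,\qquad|\TT_f|\leq|H_\tors|.$$
\end{enumerate}
\begin{proof}
Since $H$ is a faithful finitely generated $\TT$-module, its support is the whole spectrum of $\TT$. This gives (i) in characteristic zero. In characteristic $p$, we use the Hecke-equivariant exact sequence
$$
0\to H/pH\to H^*(X,\M/p\M)\to H[p]\to0.
$$
Both outer terms are $\TT$-modules, and by Nakayama's lemma every maximal ideal containing $p$ lies in the support of $H/pH$. This proves (i).

A minimal prime of $\TT$ is either maximal or has a quotient of characteristic zero. Each one of the first kind is comaximal with all the others, so the Chinese remainder theorem gives the decomposition in (ii). The rank of $\TT_0$ is the number of homomorphisms $\TT\to\CC$, which is at most $\operatorname{rank}H$ by (i). If $\mathfrak m$ is both minimal and maximal, then $\TT_{\mathfrak m}$ is a finite ring. Hence $(H_\tors)_{\mathfrak m}=H_{\mathfrak m}\neq0$, and $|\TT/\mathfrak m|\leq|(H_\tors)_{\mathfrak m}|$. We conclude by taking the product over these $\mathfrak m$.
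\end{proof}
\end{lemma}

\subsection{Galois Representations and Small Frobenius Elements}
For a rational prime $p$, let $G_p$ be the Galois group of the maximal extension of $F$ that is unramified at all finite places not dividing $pND$. We use the following result of Scholze \cite[Theorem~5.4.1, Corollaries~5.4.2 and~5.4.3]{scholze}. For cuspidal representations in characteristic zero it is also due to Harris, Lan, Taylor and Thorne \cite{hltt}.

\begin{theorem}\label{galois}
Let $F$ be totally real or CM, let $\kappa$ be $\overline{\FF}_p$ or $\overline{\Q}_p$, and let $\psi$ be a system of eigenvalues occurring in $H^*(X,\M\otimes\kappa)$. There is a continuous representation $\rho_\psi\colon G_p\to\GL_n(\kappa)$ such that
$$
\tr\bigl(\wedge^i\rho_\psi(\Frob_v)\bigr)=q_v^{i(i-1)/2}\,\psi(T_{v,i})
$$
for all $v\nmid pND$ and $1\leq i\leq n$.
\end{theorem}

\begin{remark}
The normalization above is obtained from the one in \cite{scholze} by twisting and, if necessary, dualizing. Corollary~5.4.2 there is stated for cuspidal classes, but the deduction from Theorem~5.4.1 is the same for any $\psi$ with values in $\overline{\Z}_p$. That theorem gives a determinant over the Hecke algebra of $H^j(X,\M/p^m\M)$ modulo an ideal $I$ with $I^\nu=0$, where $\nu=\nu(n,d)$. For a suitable $j$, the reduction of $\psi$ modulo $p^m$ factors through this algebra. One obtains compatible determinants modulo $p^{\lfloor m/\nu\rfloor}$, and their limit comes from a representation \cite{chenevier}.
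\end{remark}

We also need the effective Chebotarev theorem \cite[Theorem~1.1]{lmo}, \cite[Corollary~1.2]{lo}.

\begin{theorem}\label{chebotarev}
There is an effective absolute constant $c_0$ with the following property. Let $E/F$ be a finite Galois extension with $E\neq\Q$. Every conjugacy class of $\Gal(E/F)$ is the Frobenius class of a prime $v$ of $F$, unramified in $E$, with $q_v\leq|D_E|^{c_0}$. If $\zeta_E$ satisfies the Riemann hypothesis, one can take $q_v\leq c_0(\log|D_E|)^2$.
\end{theorem}

Finally, suppose that $E/\Q$ is unramified outside a finite set $P$ of primes. Hensel's bound on the different gives
\begin{equation}\label{hensel}
\log|D_E|\leq[E:\Q]\Bigl(\sum_{\ell\in P}\log\ell+|P|\log[E:\Q]\Bigr);
\end{equation}
see \cite[Section~1]{serre}.

\section{Bounds on the Size of the Cohomology}

In this section and the next, $F$ is an arbitrary number field.

\subsection{Normalization of Well-Rounded Lattices}
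A form $h$ on $L$ is \emph{well rounded} if its minimum on $L\setminus\{0\}$ is $1$ and its set $m(h)$ of minimal vectors spans $L\otimes\Q$ over $F$. In this case we call $(L,m(h))$ a \emph{well-rounded pair}. Two distinct minimal vectors $x,y$ are not congruent modulo $3L$, since $h((x-y)/3)\leq4/9$. Hence
\begin{equation}\label{kissing}
|m(h)|\leq3^{nd}.
\end{equation}

The next lemma is a coarse version of \cite[Theorem~2.2]{delatorre}, where free lattices over totally real and CM fields are treated. We need all lattices over all number fields, so we include the argument. Set
$$
U=ndD,\qquad I=(n!\,U^n)^d.
$$

\begin{lemma}\label{normalization}
Let $(L,m)$ be a well-rounded pair. There is an injective $\rint$-linear map $\Phi\colon L\to\rint^n$ such that $|\Phi(y)|\leq U$ for every $y\in m$, and $[\rint^n:\Phi(L)]\leq I$.
\begin{proof}
Write $m=m(h)$. By Banaszczyk's inequality $\lambda_1(L)\lambda_{nd}(L^*)\leq nd$ \cite[Theorem~2.1]{banaszczyk}, there are $nd$ independent homomorphisms $f\colon L\to\Z$ with $|f(x)|\leq nd\sqrt{h(x)}$ on $L\otimes\R$. Each of them is $\operatorname{Tr}_{F/\Q}\circ\varphi$ for a unique $\rint$-linear map $\varphi$ from $L$ to the codifferent. These maps span $\operatorname{Hom}_F(L\otimes\Q,F)$, so $n$ of them, say $\varphi_1,\dots,\varphi_n$, are independent over $F$. The different has norm $D$ and thus contains $D$. Therefore $\Phi=(D\varphi_1,\dots,D\varphi_n)$ embeds $L$ in $\rint^n$.

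Let $y\in m$ and fix $i$. Choose $a\in\fr$ with $|e(a)|=1$ and $e(a\varphi_i(y))\geq0$ for every embedding $e$. Then $h(ay)=h(y)=1$, so
$$
\sum_e|e(\varphi_i(y))|=\operatorname{Tr}(\varphi_i(ay))\leq nd.
$$
This shows that $|\Phi(y)|\leq U$. Now take $F$-independent vectors $y_1,\dots,y_n\in m$, and let $P$ have columns $\Phi(y_j)$. As $P\rint^n\subseteq\Phi(L)$, the index of $\Phi(L)$ is at most $|N_{F/\Q}(\det P)|\leq I$.
\end{proof}
\end{lemma}

\begin{lemma}\label{bases}
There are at most $Q^{O(1)}$ isomorphism classes of well-rounded pairs. Moreover, one can attach to each pair $(L,m)$ a nonempty set of $\Z$-bases of $L$, called \emph{adapted}, compatibly with isomorphisms and with the following property. If $(L,m)$ and $(L,m')$ are well-rounded pairs with $m'\subseteq m$, the transition matrices between their adapted bases, in both directions, have entries of absolute value at most $Q^{O(1)}$.
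\begin{proof}
The class of $(L,m)$ is determined by $(\Phi(L),\Phi(m))$. By the Hermite normal form, $\Z^{nd}$ has at most $(I+1)^{(nd)^2}$ subgroups of index at most $I$. The points of $\rint^n$ are $1$-separated for $|\cdot|$, so at most $(2U+1)^{nd}$ of them satisfy $|x|\leq U$. Together with \eqref{kissing}, this proves the first assertion.

For the trace metric on $\fr^n$, the lattice $\Phi(L)$ has covolume between $1$ and $D^{n/2}I$, and its nonzero vectors have length at least $1$. By Minkowski's second theorem, it has a basis of vectors of length at most $Q^{C_1}$, for some $C_1=O(1)$. We call a basis of $L$ adapted if it is mapped to such a basis by some $\Phi$ as in Lemma~\ref{normalization}. By Cramer's rule, the coordinates of $x\in L$ in this basis are at most $Q^{O(1)}|\Phi(x)|$.

Let $\Phi$ and $\Phi'$ correspond to $m$ and $m'$. Choose $F$-independent $y_1,\dots,y_n\in m'$, and let $P$ and $P'$ have columns $\Phi(y_j)$ and $\Phi'(y_j)$. Their determinants are nonzero algebraic integers whose conjugates are at most $n!\,U^n$ in absolute value. Hence every conjugate is at least $(n!\,U^n)^{1-d}$ in absolute value. It follows that $\Phi\Phi'^{-1}=PP'^{-1}$ and its inverse have operator norm at most $Q^{O(1)}$, which proves the second assertion.
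\end{proof}
\end{lemma}

\subsection{A Bound for the Rank and the Torsion}

\begin{theorem}\label{size}
We have $\operatorname{rank}H\leq Q^{O(1)}$ and $\log|H_\tors|\leq Q^{O(1)}$.
\begin{proof}
By a theorem of Ash \cite{ash}, the well-rounded forms on $L$ constitute a $\GL(L)$-equivariant deformation retract of the space of forms modulo scalars. This retract is a locally finite complex of convex polytopes, whose open cells are obtained by fixing $m(h)$. We take its barycentric subdivision and divide by the groups $\operatorname{Aut}(L,\eta)$, which act freely. Thus $X$ deformation retracts onto a $\Delta$-complex $Y$, whose $j$-simplices are the isomorphism classes of tuples
$$
(L,\eta,m_0\subsetneq\dots\subsetneq m_j)
$$
with every $(L,m_i)$ well rounded. By Lemma~\ref{bases}, there are $Q^{O(1)}$ choices for $(L,m_j)$. There are at most $N^{n^2d}$ choices for $\eta$, and $O(1)$ choices for the rest of the chain by \eqref{kissing}. Hence the cochain complex $C^*(Y,\M)$ has total rank $R\leq Q^{O(1)}$. This bounds the rank of $H$.

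For each simplex, choose a representative and a basis of $L$ adapted to $m_j$, and give $\M_L$ the corresponding monomial basis. An entry of the coboundary matrix is a signed sum of $O(1)$ entries of symmetric powers, of degree at most $k$, of direct sums of the transition matrices in Lemma~\ref{bases}. So all entries are at most $A=Q^{O(k+1)}$ in absolute value.

The group $H_\tors$ embeds in the torsion subgroup of the cokernel of this matrix. The order of the latter divides every nonzero minor of maximal size. As in Gabber's lemma \cite{soule_vandiver}, Hadamard's inequality gives $|H_\tors|\leq(A\sqrt R)^R$.
\end{proof}
\end{theorem}

\begin{remark}
For $\GL_n(\rint)$ with constant coefficients, estimates of this type with explicit exponents are proved in \cite{soule_integers,delatorre}. Only the polynomial dependence on $Q$ matters here.
\end{remark}

\section{Bounds in Characteristic Zero}

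\subsection{Cuspidal Supports}
By Franke's theorem \cite[Theorem~18]{franke}, $H\otimes\CC$ is computed by automorphic forms. By \cite{langlands}, every automorphic representation is a constituent of one induced from a cuspidal representation of a Levi subgroup. Comparing infinitesimal characters and $K(N)$-fixed vectors, one obtains the following standard description.

\begin{theorem}\label{support}
Let $\psi\colon\TT\to\CC$ be a homomorphism. There are cuspidal automorphic representations $\pi_j$ of $\GL_{n_j}(\mathbb A_F)$, not necessarily unitary, with $\sum_jn_j=n$, such that:
\begin{enumerate}[label=(\roman*)]
\item each $\pi_j$ has a nonzero vector fixed by the principal congruence subgroup of level $N$;
\item the $n_jd$ coordinates of the infinitesimal character of $\pi_j$ lie in $\frac12\Z$ and have absolute value at most $k+n$;
\item for $v\nmid N$, the number $q_v^{-i(n-i)/2}\psi(T_{v,i})$ is the $i$-th elementary symmetric function of the union of the Satake parameters of the $\pi_j$ at $v$.
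\end{enumerate}
\end{theorem}

Let $s_j$ be the mean of the coordinates in (ii), and write $\pi_j=\sigma_j\otimes|\det|^{s_j}$. Then
\begin{equation}\label{exponents}
s_j\in c\,\Z,\qquad|s_j|\leq k+n,\qquad\text{where }c=\frac1{2d\,n!}.
\end{equation}
The central character of $\sigma_j$ is trivial on the diagonal copy of $\R_{>0}$. In particular $\sigma_j$ is unitary. We denote by $\mathcal A$ the set of all the $\sigma_j$ that arise as $\psi$ varies.

By Jacquet and Shalika \cite{jacquet_shalika}, the Satake parameters of $\sigma\in\mathcal A$ at $v$ have absolute value at most $q_v^{1/2}$. Consequently,
\begin{equation}\label{eigenvalues}
|\psi(T_{v,i})|\leq q_v^{O(k+1)}.
\end{equation}

\subsection{Bounds for Rankin--Selberg $L$-Functions}
For $\sigma,\tau\in\mathcal A$,, let $L_{\sigma\tau}(s)$ be the Euler product of $\sigma\times\widetilde\tau$ over the finite places not dividing $N$. If $a_\sigma(v^m)$ is the $m$-th power sum of the Satake parameters of $\sigma$ at $v$, then
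\begin{equation}\label{log}
\log L_{\sigma\tau}(s)=\sum_{v\nmid N}\sum_{m\geq1}\frac{a_\sigma(v^m)\overline{a_\tau(v^m)}}{m\,q_v^{ms}}.
\end{equation}
This series converges absolutely for $\re s>1$. The completed $L$-function satisfies the usual functional equation and has finite order. It is entire if $\sigma\neq\tau$, and its only poles are simple ones at $0$ and $1$ if $\sigma=\tau$. For these facts see \cite{jacquet_shalika,moeglin_waldspurger,gelbart_shahidi}, or the summary in \cite{brumley}.

\begin{lemma}\label{upper}
The function $(s-1)L_{\sigma\tau}(s)$ is entire, and $L_{\sigma\sigma}(0)=0$. We have $L_{\sigma\tau}(s)=O(1)$ for $\re s\geq3$, and
$$
|(s-1)L_{\sigma\tau}(s)|\leq\bigl(Q(1+|s|)\bigr)^{O(1)}\qquad\text{for }-2\leq\re s\leq3.
$$
\begin{proof}
The reciprocals of the local factors are entire. Every local factor of $\sigma\times\widetilde\sigma$ has a pole at $0$, because its parameter contains the trivial representation. At least two local factors are omitted from $L_{\sigma\sigma}$, one archimedean and one at a prime dividing $N$. This proves the first sentence.

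At every finite place, the local roots of $\sigma\times\widetilde\tau$ have absolute value at most $q_v$. This gives the bound for $\re s\geq3$, also for the product over all finite places. A generic representation of $\GL_m(F_v)$ with a fixed vector of principal level $v^a$ has conductor exponent at most $ma$ \cite{miyauchi_yamauchi}. By \cite{bushnell_henniart}, the conductor of $\sigma\times\widetilde\tau$ is then at most $Q^{O(1)}$, including the contribution of the discriminant. The archimedean parameters are $O(k+1)$ by Theorem~\ref{support}(ii). The functional equation and the Phragm\'en--Lindel\"of principle now give the stated bound for the product over all finite places. Removing the factors at $v\mid N$ costs at most $\prod_{v\mid N}(1+q_v^3)^{n^2}\leq Q^{O(1)}$.
\end{proof}
\end{lemma}

For a fixed field, lower bounds of the following kind are due to Brumley \cite{brumley}. We give a version of his positivity argument, since we need uniformity in $D$.

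\begin{lemma}\label{lower}
Let $\sigma,\tau\in\mathcal A$. Each of the following numbers has absolute value at least $Q^{-O(1)}$:
\begin{enumerate}[label=(\roman*)]
\item the residue of $L_{\sigma\sigma}$ at $1$;
\item $L_{\sigma\tau}(1)$, if $\sigma\neq\tau$;
\item $L_{\sigma\tau}(1+\delta)$, for real $\delta\geq c$.
\end{enumerate}
\begin{proof}
Put $Z=L_{\sigma\sigma}$ in case (i), and $Z=L_{\sigma\sigma}L_{\tau\tau}L_{\sigma\tau}L_{\tau\sigma}$ in case (ii). By \eqref{log}, $\log Z$ has nonnegative coefficients. So $Z=\sum b_mm^{-s}$ with $b_m\geq0$ and $b_1=1$. Since $Z(0)=0$, the only possible pole of $Z(s)\Gamma(s)$ in $\re s\geq-\frac12$ is at $1$. For $x\geq1$, Mellin inversion and Lemma~\ref{upper} give
$$
\exp(-1)\leq\sum_mb_m\exp(-m/x)=\Res_{s=1}\,Z(s)\Gamma(s)x^s+O\bigl(Q^{O(1)}x^{-1/2}\bigr).
$$
Hence the residue has absolute value at least $\frac14$ for some $x\leq Q^{O(1)}$.

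In case (i), this residue is $x$ times the residue of $L_{\sigma\sigma}$, and we are done. In case (ii), put $g(s)=(s-1)^2L_{\sigma\sigma}(s)L_{\tau\tau}(s)\Gamma(s)x^s$. As $L_{\tau\sigma}(s)=\overline{L_{\sigma\tau}(\bar s)}$, the residue equals
$$
g'(1)\,|L_{\sigma\tau}(1)|^2+2g(1)\re\bigl(L'_{\sigma\tau}(1)\overline{L_{\sigma\tau}(1)}\bigr).
$$
By Lemma~\ref{upper} and Cauchy's estimates, its absolute value is at most $Q^{O(1)}|L_{\sigma\tau}(1)|$. This proves (ii).

For (iii), we apply $2|ab|\leq|a|^2+|b|^2$ to each term of \eqref{log}. This gives
$$
2\,|\log L_{\sigma\tau}(1+\delta)|\leq\log L_{\sigma\sigma}(1+c)+\log L_{\tau\tau}(1+c)=O(\log Q),
$$
as required.
\end{proof}
\end{lemma}

\subsection{Separation of Systems of Eigenvalues}

\begin{theorem}\label{separation}
There is a number $B_0\leq Q^{O(1)}$ such that any two distinct homomorphisms $\psi,\psi'\colon\TT\to\CC$ differ on some $T_{v,i}$ with $q_v\leq B_0$.
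\begin{proof}
Suppose that $\psi$ and $\psi'$ agree on all $T_{v,i}$ with $q_v\leq B$, where $B\geq1$. Consider the two multisets of pairs $(\sigma_j,s_j)$ given by Theorem~\ref{support}. They are different, because $\psi\neq\psi'$. Remove their common part, and index what remains by disjoint sets $J$ and $J'$. For $v\nmid N$ with $q_v\leq B$, the unions of the Satake parameters of the $\pi_j$ over $J$ and over $J'$ still coincide.

Choose $j_0\in J\cup J'$ with $s_{j_0}$ minimal. By symmetry we may assume that $j_0\in J$. Put $\sigma=\sigma_{j_0}$ and $\delta_j=s_j-s_{j_0}$, so that $\delta_j\in c\,\Z_{\geq0}$ by \eqref{exponents}. Define
$$
Z(s)=\prod_{j\in J}L_{\sigma_j\sigma}(s+\delta_j),\qquad Z^*(s)=\prod_{j\in J'}L_{\sigma_j\sigma}(s+\delta_j).
$$
Their Euler factors agree for $q_v\leq B$. Hence $Z-Z^*=\sum_mc_mm^{-s}$ with $c_m=0$ for all $m\leq B$.

The pair $(\sigma,s_{j_0})$ does not occur in $J'$, so $Z^*$ is holomorphic for $\re s>1-c$. In this half-plane the only pole of $Z$ is at $1$. By Lemma~\ref{lower}, its order is the multiplicity $\mu\geq1$ of $(\sigma,s_{j_0})$ in $J$, and its leading Laurent coefficient $\lambda$ satisfies $|\lambda|\geq Q^{-O(1)}$.

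Fix a nonzero smooth function $W_0\geq0$ with compact support in $(0,1)$, and let $\widetilde W_0$ be its Mellin transform. The function $W=(-t\frac{d}{dt}-1)^{\mu-1}W_0$ is supported in $(0,1)$ and has Mellin transform $(s-1)^{\mu-1}\widetilde W_0(s)$. We apply Mellin inversion and move the contour to $\re s=1-c/2$. On this line, each $s+\delta_j$ is at distance at least $c/2$ from $1$. Therefore Lemma~\ref{upper} gives
$$
0=\sum_mc_mW(m/B)=\lambda\,\widetilde W_0(1)\,B+O\bigl(Q^{O(1)}B^{1-c/2}\bigr).
$$
It follows that $B^{c/2}\leq Q^{O(1)}$.
\end{proof}
\end{theorem}

\section{Generators of the Reduced Hecke Algebra}

\subsection{A Subring of Bounded Index}
We may assume that $B_0\geq2$.

\begin{theorem}\label{finite_index}
For every number field $F$, the index $\Delta=[\Tred:\TT(B_0)]$ is finite, and $\log\Delta\leq Q^{O(1)}$.
\begin{proof}
Let $\psi_1,\dots,\psi_r$ be the homomorphisms $\TT_0\to\CC$. They embed $\TT_0$ in $\CC^r$, and $r=\operatorname{rank}\TT_0\leq Q^{O(1)}$ by Lemma~\ref{structure} and Theorem~\ref{size}. By Theorem~\ref{separation}, the operators $T_{v,i}$ with $q_v\leq B_0$ separate the $\psi_a$. By Lagrange interpolation, the monomials of degree less than $r$ in these operators span $\CC^r$. Choose $r$ independent monomials $t_1,\dots,t_r$, and let $\Lambda\subseteq\TT_0$ be their $\Z$-span.

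The discriminant of $\TT_0$ is a nonzero integer. Using \eqref{eigenvalues}, we obtain
$$
[\TT_0:\Lambda]\leq[\TT_0:\Lambda]\,|\operatorname{disc}\TT_0|^{1/2}=\bigl|\det(\psi_a(t_b))\bigr|\leq r!\,B_0^{O((k+1)r^2)}.
$$
The projection of $\TT(B_0)$ to $\TT_0$ contains $\Lambda$. Hence
$$
\Delta\leq[\TT_0:\Lambda]\,|\TT_f|\leq[\TT_0:\Lambda]\,|H_\tors|,
$$
and Theorem~\ref{size} completes the proof.
\end{proof}
\end{theorem}

\begin{remark}
For classical modular forms, bounds on Hecke eigenvalues were used in a similar way by Murty \cite{murty} to bound congruence primes.
\end{remark}

\subsection{The Primes Dividing the Index}
The next lemma is a form of Faltings's argument \cite[Satz~5]{faltings}. We state it for functions, so that representations of both characteristics can be treated together, and no field of definition has to be chosen for them. If $\kappa$ is a finite extension of $\Q_p$ or of $\FF_p$, we write $\deg\kappa$ for its degree.

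\begin{lemma}\label{faltings_lemma}
Let $G$ be a profinite group, and let $\kappa_1,\dots,\kappa_t$ be finite extensions of $\Q_p$ or $\FF_p$. For each $a$, let $\theta_a\colon G\to\kappa_a$ be the trace of a continuous representation of dimension $m_a$ over $\overline\kappa_a$. Put
$$
\theta=(\theta_1,\dots,\theta_t),\qquad R=\sum_am_a^2\deg\kappa_a.
$$
Then $G$ has an open normal subgroup $G'$ of index at most $p^{R^2}$ with the following property. If a subset $\Sigma\subseteq G$ maps onto $G/G'$, then $\theta(G)$ lies in the $\Z_p$-span of $\theta(\Sigma)$ in $\prod_a\kappa_a$.
\begin{proof}
Let $G$ act on functions by $(g\theta)(x)=\theta(xg)$, and let $V_a$ be the $\kappa_a$-span of the translates of $\theta_a$. These translates are linear combinations of $m_a^2$ matrix coefficients over $\overline\kappa_a$. Since they take values in $\kappa_a$, we have $\dim_{\kappa_a}V_a\leq m_a^2$. Evaluation at finitely many points of $G$ gives coordinates on $V_a$. Hence $G$ acts continuously on $\bigoplus_aV_a$, and the orbit of $\theta$ is compact.

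Let $V$ be the $\Z_p$-span of this orbit. Its projection to the summands of characteristic zero is bounded, and thus is a free $\Z_p$-module of finite rank. The kernel of this projection is an $\FF_p$-subspace of the remaining summands. Therefore $V$ is generated by at most $R$ elements. Let $G'$ be the kernel of the action on $V/pV$. It is open, and its index is at most $p^{R^2}$.

If $\Sigma$ maps onto $G/G'$, the functions $\gamma\theta$ with $\gamma\in\Sigma$ generate $V/pV$. By Nakayama's lemma, they generate $V$. So every $g\theta$ is a finite sum $\sum_{\gamma\in\Sigma}c_\gamma\,\gamma\theta$ with $c_\gamma\in\Z_p$. Evaluating at the identity gives $\theta(g)=\sum c_\gamma\theta(\gamma)$.
\end{proof}
\end{lemma}

\begin{theorem}\label{generation}
Let $F$ be totally real or CM. Then $\TT(B_1)=\Tred$ for some
$$
B_1\leq\exp\bigl(\exp(Q^{O(1)})\bigr).
$$
If Dedekind zeta functions satisfy the Riemann hypothesis, one can take $B_1\leq\exp(Q^{O(1)})$.
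\begin{proof}
For $B\geq B_0$, the index of $\TT(B)$ divides $\Delta$. It suffices to find, for each prime $p\mid\Delta$, a number $B$ of the stated size such that $\TT(B)\otimes\Z_p=\Tred\otimes\Z_p$. Fix such a prime. By Theorem~\ref{finite_index},
\begin{equation}\label{p_bound}
\log p\leq Q^{O(1)}.
\end{equation}

By Lemma~\ref{structure}, we have an embedding
$$
\Tred\otimes\Z_p\hookrightarrow(\TT_0\otimes\Q_p)\times(\TT_f\otimes\Z_p)=\prod_a\kappa_a,
$$
where each $\kappa_a$ is a finite extension of $\Q_p$ or $\FF_p$. By Theorem~\ref{size},
$$
\sum_a\deg\kappa_a\leq\operatorname{rank}H+\log_2|H_\tors|\leq Q^{O(1)}.
$$
Let $\psi_a\colon\Tred\to\kappa_a$ be the projections, and let $\rho_a$ be the representations attached to them by Lemma~\ref{structure}(i) and Theorem~\ref{galois}. The function $\theta_{a,i}=\tr\wedge^i\rho_a$ takes values in $\kappa_a$, since it does so on the dense set of Frobenius elements. We apply Lemma~\ref{faltings_lemma} to $G_p$ and the family of all the $\theta_{a,i}$. Here $R\leq Q^{O(1)}$. Let $E'/F$ be the Galois extension cut out by the resulting subgroup.

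We need Frobenius elements at primes not dividing $pND$, so we force the other primes to ramify. Let $E=E'(\zeta)$, where $\zeta$ is a root of unity of order $(pND)^{d+1}$. Every prime of $E$ above a divisor of $pND$ has ramification index at least $2^d>d$ over $\Q$. Hence the primes of $F$ that ramify in $E$ are exactly those dividing $pND$. By \eqref{p_bound} and \eqref{hensel},
$$
[E:\Q]\leq d\,p^{R^2}(pND)^{d+1}\leq\exp(Q^{O(1)}),\qquad\log|D_E|\leq\exp(Q^{O(1)}).
$$
By Theorem~\ref{chebotarev}, there is a number $B$ of the stated size such that the Frobenius classes of the primes $v\nmid pND$ with $q_v\leq B$ cover $\Gal(E/F)$. By \eqref{p_bound}, we may also assume that $B\geq(pD)^d$.

Let $\Sigma\subseteq G_p$ be the union of the Frobenius classes of these primes. It maps onto $\Gal(E'/F)$. Let $w\nmid pND$. Since the $\theta_{a,i}$ are class functions, Lemma~\ref{faltings_lemma} and Theorem~\ref{galois} give coefficients $c_v\in\Z_p$ such that
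$$
q_w^{i(i-1)/2}\,T_{w,i}=\sum_{\substack{v\nmid pND\\ q_v\leq B}}c_v\,q_v^{i(i-1)/2}\,T_{v,i}.
$$
This equality holds in $\prod_a\kappa_a$, and hence in $\Tred\otimes\Z_p$. As $q_w$ is a unit in $\Z_p$, we get $T_{w,i}\in\TT(B)\otimes\Z_p$. The remaining primes $w\nmid N$ divide $pD$, so they satisfy $q_w\leq B$. Thus $\TT(B)\otimes\Z_p$ contains every generator of $\Tred\otimes\Z_p$.
\end{proof}
\end{theorem}

\begin{remark}
The hypothesis on $F$ enters only through Theorem~\ref{galois}. The same bound holds for any number field over which these representations exist.
\end{remark}

\section{Two Criteria for Congruences}

\subsection{A Sturm Bound for All Primes}

\begin{theorem}\label{sturm_all}
Let $F$ be totally real or CM, and let $B_1$ be as in Theorem~\ref{generation}.
\begin{enumerate}[label=(\roman*)]
\item Let $p$ be any prime. If two systems of eigenvalues occurring in $H^*(X,\M\otimes\overline{\FF}_p)$ agree on the $T_{v,i}$ with $q_v\leq B_1$, then they agree on all $T_{v,i}$.
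\item Let $\mathfrak a$ be any ideal in the ring $\overline\Z$ of algebraic integers. If two systems of eigenvalues occurring in $H\otimes\CC$ are congruent modulo $\mathfrak a$ on the $T_{v,i}$ with $q_v\leq B_1$, then they are congruent modulo $\mathfrak a$ on all $T_{v,i}$.
\end{enumerate}
\begin{proof}
By Lemma~\ref{structure}(i), the two systems define ring homomorphisms from $\Tred$ to $\overline{\FF}_p$ in the first case, and to $\overline\Z/\mathfrak a$ in the second. They agree on $\TT(B_1)=\Tred$.
\end{proof}
\end{theorem}

\begin{remark}
Let $n=2$ and let $F$ be imaginary quadratic. Bianchi eigenforms of weight $a+2$ occur in the cohomology with coefficients $\Sym^a\otimes\overline{\Sym^a}$. So Theorem~\ref{sturm_all}, with $k=2a$, is a Sturm bound for all these forms of weight at most $a+2$ and level dividing $N$. The two classes may have different weights and degrees, and either may be Eisenstein. In (i), either may also be a torsion class with no lift to characteristic zero.
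\end{remark}

\subsection{A Polynomial Bound for Almost All Primes}

\begin{theorem}\label{sturm_generic}
Let $F$ be any number field. The two assertions of Theorem~\ref{sturm_all} hold with $B_0\leq Q^{O(1)}$ in place of $B_1$, provided that $p$, respectively $\mathfrak a$, is prime to $\Delta$. This excludes at most $Q^{O(1)}$ rational primes.
\begin{proof}
Suppose that two homomorphisms $\psi,\psi'$ from $\Tred$ to a ring agree on $\TT(B_0)$. Since $\Delta\Tred\subseteq\TT(B_0)$, we have $\Delta(\psi-\psi')=0$. They are therefore equal if $\Delta$ is invertible in that ring. Finally, $\Delta$ has at most $\log_2\Delta\leq Q^{O(1)}$ prime factors, by Theorem~\ref{finite_index}.
\end{proof}
\end{theorem}

\end{document}
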